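\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}[Lemma]{Theorem}
\newcommand{\bX}{{\bf X}}
\newcommand{\bY}{{\bf Y}}
\newcommand{\bx}{{\bf x}}
\newcommand{\by}{{\bf y}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\NN}{{\cal N}}
\newcommand{\cvd}{l^2_{\searrow}}
\newcommand{\PD}{{\rm PD}}
\newcommand{\Frag}{{\rm Frag}}
\def\endpf{\hfill$\Box$\medskip}

\begin{document}
\title{Standard multiplicative coalescent marginals are spectral weights of the white noise Schr\"odinger operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The standard multiplicative coalescent $(\bX^*(t),\,t\in\R)$ describes the large components of the near-critical Erd\H{o}s--R\'enyi graph. Aldous (1997) identified $\bX^*(t)$ with the excursion lengths of a Brownian motion with parabolic drift.

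We prove a spectral description of the same law. Consider $-\frac12\frac{d^2}{ds^2}+W'(s)$ on the half-line, where $W'$ is white noise, with boundary condition $f'(0)=-tf(0)$. As $f$ runs over the normalized eigenfunctions, the ranked values $f(0)^2$ have exactly the law of $\bX^*(t)$. Given these values, the eigenvalues are independent with explicit densities. As a consequence, Aldous' law is also the universal weak disorder limit of the boundary weights in the one-dimensional Anderson model.

The description persists when a block of mass $x$ also splits at rate $\theta x^2/2$. The operator is then the spiked stochastic Airy operator with $\beta=2\theta$, and each weight is broken according to the Poisson--Dirichlet law $\PD(\theta)$. Thus the Erd\H{o}s--R\'enyi critical window is the case $\beta=0$ of the Baik--Ben~Arous--P\'ech\'e window of random matrix theory, and the critical window of random transpositions is the case $\beta=2$. Behind these results is an identity which is exact before any limit is taken.
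\end{abstract}

\section{Introduction}
\subsection{Merging, with and without splitting}
Let $\cvd$ be the set of non-increasing, non-negative, square summable sequences, with the $l^2$ distance. The terms of $\bx\in\cvd$ are the masses of its {\em blocks}. Fix $\theta\ge0$. In the {\em split-merge process} with parameter $\theta$,
\begin{equation}\label{dyn}
\begin{array}{c}
\mbox{two blocks of masses $x$ and $y$ merge at rate $xy$, and}\\
\mbox{a block of mass $x$ is cut at a uniform point at rate $\theta x^2/2$.}
\end{array}
\end{equation}
For $\theta=0$ this is the {\em multiplicative coalescent}, which governs the component sizes of the random graph. For $\theta=1$ it is the continuous analogue of the cycle lengths of a permutation undergoing random transpositions.

Write $\sigma_r(\bx)=\sum_i x_i^r$. The critical window is described by initial states $\bx^{(n)}$ and times $q_n$ such that
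\begin{equation}\label{dust}
\frac{\sigma_3(\bx^{(n)})}{\sigma_2(\bx^{(n)})^3}\to1,\qquad
\frac{x^{(n)}_1}{\sigma_2(\bx^{(n)})}\to0,\qquad
q_n-\frac1{\sigma_2(\bx^{(n)})}\to t\in\R .
\end{equation}
These conditions force $q_n\to\infty$. The basic example has $n$ blocks of mass $n^{-2/3}$ and $q_n=n^{1/3}+t$. Let $W$ be a standard Brownian motion.

\begin{Theorem}[Aldous \cite{Ald}]\label{TAld}
(a) The multiplicative coalescent is a Feller process on $\cvd$.\\
(b) It has a version $(\bX^*(t),\,t\in\R)$, called standard, for which $\bX^*(t)$ has the law of the ranked excursion lengths of $s\mapsto W(s)+ts-s^2/2$ above its past minima.\\
(c) If each $\bx^{(n)}$ has finitely many blocks and (\ref{dust}) holds, then the coalescent started from $\bx^{(n)}$, at time $q_n$, converges in law to $\bX^*(t)$ in $\cvd$.
\end{Theorem}

Processes indexed by all of $\R$ are called {\em eternal}. Aldous and Limic \cite{AL} classified the eternal multiplicative coalescents, and Limic \cite{Lim} showed that the excursions of a single L\'evy-type path encode each non-constant extreme one at all times (see also \cite{BM,MR}). We describe $\bX^*(t)$ without excursions, and in a way that extends to $\theta>0$.

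\subsection{White noise operators on the half-line}
For $\theta\geq0$ and $t\in\R$ consider
\begin{equation}\label{op}
H_{\theta,t}=-\frac12\frac{d^2}{ds^2}+\theta s+W'(s)\ \mbox{ on }L^2(0,\infty),\qquad f'(0)=-t f(0).
\end{equation}
With $Q(s)=\theta s^2/2+W(s)$, the equation $H_{\theta,t}f=zf$ means that $f$ and $g=f'-2Qf$ solve
\begin{equation}\label{ode}
f'=2Qf+g,\qquad g'=-(4Q^2+2z)f-2Qg .
\end{equation}
Weyl's theory applies, and almost surely the limit point case holds at infinity; see \cite{DL} for $\theta=0$ and \cite{Min} for $\theta>0$. So $H_{\theta,t}$ is self-adjoint, and for ${\rm Im}\,z>0$ the differential equation has a square integrable solution $\psi_z$, unique up to a factor. The {\em spectral measure} $\mu_{\theta,t}$ is the measure in the Herglotz representation of
\begin{equation}\label{weyl}
G(z)=\frac{-2\psi_z(0)}{\psi_z'(0)+t\psi_z(0)} .
\end{equation}
Its atoms are the eigenvalues. An eigenvalue with normalized real eigenfunction $f$ has mass $f(0)^2$, which we call its {\em weight}.

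The operator $H_{0,t}$ is the continuous Anderson Hamiltonian. Its integrated density of states, found by Frisch and Lloyd \cite{FL} and Halperin \cite{Hal}, is
\begin{equation}\label{ids}
\NN(E)=\left(\sqrt{\frac\pi2}\int_0^\infty x^{-1/2}e^{-xE-x^3/24}\,dx\right)^{-1}.
\end{equation}
For $\theta>0$ put $\beta=2\theta$. The substitution $y=\beta^{1/3}s$ turns $2\beta^{-2/3}H_{\theta,t}$ into the stochastic Airy operator $-d^2/dy^2+y+2\beta^{-1/2}W'(y)$ of \cite{RRV}, with boundary condition $f'(0)=-\beta^{-1/3}tf(0)$. Its spectrum is discrete and simple. Bloemendal and Vir\'ag \cite{BV} proved that it describes the critical window of the Baik--Ben~Arous--P\'ech\'e transition \cite{BBP}, in which a rank one perturbation pulls an eigenvalue out of the spectrum of a random matrix.

\subsection{The main results}
Let $\PD(c)$ be the Poisson--Dirichlet law, that is, the law of the ranked jumps of a gamma process on $[0,c]$ divided by their sum. For $\theta>0$ and a family of weights $w=(w_k)$, let $\Frag_\theta(w)$ be obtained by breaking each $w_k$ in independent $\PD(\theta)$ proportions and ranking all the pieces. Our starting point is an exact identity, which is easiest to state for $\theta=1$.

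\medskip\noindent
{\bf Claim (Proposition \ref{Pexact}, special case)} {\em Let $M$ be an $m\times m$ GUE matrix, with density proportional to $e^{-{\rm Tr}\,M^2/2}$. Let $w_1,\ldots,w_m$ be the squared moduli of the first coordinates of the unit eigenvectors of $M+\gamma e_1e_1^T$. Then $\Frag_1(w)$ has the law at time $\gamma^2$ of the split-merge process with $\theta=1$ started from $\PD(m)$.}

\medskip
The outlying eigenvalue and the giant blocks both appear at $\gamma^2\approx m$. Rescaling near this point for $\theta=0$ gives our main theorem.

\begin{Theorem}\label{Tmain}
For every $t\in\R$, the ranked weights $f(0)^2$ of $H_{0,t}$ have the law of $\bX^*(t)$. More precisely,
\[
\mu_{0,t}\ \stackrel{d}{=}\ \sum_i X_i^*(t)\,\delta_{E_i},
\]
where, given $\bX^*(t)$, the $E_i$ are independent and $E_i$ has density proportional to $e^{-X_i^*(t)E}\,\NN(E)$.
\end{Theorem}

With splitting, the statement reads as follows.

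\begin{Theorem}\label{Tsm}
For every $\theta>0$ there is an eternal split-merge process $\bX^\theta$ with the following properties.\\
(a) If (\ref{dust}) holds and $\bX^{(n)}$ is the split-merge process started from $\bx^{(n)}$, then $\bX^{(n)}(q_n+\cdot)$ converges to $\bX^\theta(t+\cdot)$ in finite-dimensional distributions on $\cvd$. For $\theta=1$ and $q_n=n^{1/3}+t$, the same holds for $n^{-2/3}$ times the cycle lengths of a permutation of $n$ elements which starts at the identity and is multiplied by each transposition at rate $n^{-4/3}$.\\
(b) For every $t$, $\bX^\theta(t)$ has the law of $\Frag_\theta$ applied to the weights of $H_{\theta,t}$.
\end{Theorem}

Part (a) follows rather quickly from Theorem \ref{TAld}, and the substance is in (b). For $\theta=1$, the critical cycles of random transpositions have the same limit as the fragmented eigenvector overlaps of the critically spiked GUE.

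Theorem \ref{Tmain} also brings into the domain of attraction of Aldous' law a family of models with no graph and no merging.

\begin{Theorem}\label{Tand}
Let $V_1,V_2,\ldots$ be i.i.d.\ with mean $0$, variance $1$, and a density of finite Fisher information. Consider the Anderson model
\[
u\ \mapsto\ -\tfrac12(u_{k+1}-2u_k+u_{k-1})+h^{3/2}V_ku_k,\quad k\ge1,\qquad u_0=(1+th)u_1 .
\]
Rank the numbers $u_1^2/h$, where $u$ runs over the eigenvectors with $\sum_{k\geq 1} u_k^2=1$. As $h\to0$, this sequence converges in law to $\bX^*(t)$ in the product topology.
\end{Theorem}

The spectral identities hold for one $t$ at a time. Unlike the encoding of \cite{Lim}, they are not claimed to hold jointly in $t$ for a fixed $W$.

\subsection{Comments on the literature and related work}
The invariance of $\PD(\theta)$ under (\ref{dyn}) is well known, see \cite{MZZ} and its references. The phase transition of random transpositions was studied by Berestycki and Durrett \cite{BD}, and Schramm \cite{Sch} proved that the supercritical cycles follow $\PD(1)$. The computation in Section \ref{Smeet} has an algebraic ancestor: splitting and merging of cycles corresponds to the Laplace--Beltrami operator acting on power sums, a fact used by Diaconis and Hanlon \cite{DH} and by L\'evy \cite{Levy}. Okounkov \cite{Ok} linked products of transpositions to the GUE edge for a different purpose.

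On the matrix side we use the tridiagonal models of Dumitriu and Edelman \cite{DE}, and the theorem of Nakano, Trinh and Trinh \cite{NTT} that their spectral measures become Dirichlet processes at high temperature. The white noise operator appears at the high temperature edge in Allez and Dumaz \cite{AD}. For $\beta>0$ and the Dirichlet boundary condition, the spectral weights are known to be gamma variables \cite{GH,PP}. Limit laws for critical eigenvector overlaps were obtained in \cite{BW,BWZ}.

Localization for the white noise operator is known \cite{DL}. The proof of Theorem \ref{Tand} needs a form of it that is uniform in $h$, for which we adapt the method of Kotani and Simon \cite{KS}.

Brownian excursion areas occur both in the intensity of $\bX^*(t)$ \cite{JS} and in the stochastic Airy semigroup \cite{GS}. Beyond such coincidences of formulas, we know of no earlier link between the multiplicative coalescent and random Schr\"odinger operators.

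\bigskip
Sections \ref{Ssm} and \ref{Sjac} introduce the two objects to be compared, and Section \ref{Smeet} proves the exact identity between them. Section \ref{Slim} takes scaling limits. The three theorems are deduced in Section \ref{Sconc}, and Section \ref{Sq} lists some questions. The letter $C$ denotes constants that may change from line to line.

\section{Split-merge processes}\label{Ssm}
Represent the blocks of $\bx\in\cvd$ by disjoint intervals. Throw pairs of points $(u,v)$ on their union according to two independent Poisson processes, with intensities $\frac12\,du\,dv$ and $\frac\theta2\,du\,dv$ per unit time. A pair of the first kind merges the blocks containing its points. A pair of the second kind whose points lie in the same block cuts that block at an independent uniform quantile.

Ignoring the second kind gives a multiplicative coalescent $\bY$. Call a pair of the second kind an {\em attempt} if its points lie in the same block of $\bY$. Attempts occur at rate $\theta\|\bY\|^2/2$, so a bounded time interval contains finitely many, and between them the dynamics is that of the coalescent. This defines the split-merge process $\bX$. It refines $\bY$, and its restriction to a block of $\bY(q)$ depends only on the pairs that fell inside that block.

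If all masses are multiples of $\delta>0$, the {\em $\delta$-rounded} process is defined by rounding the two pieces of each cut to the nearest multiples of $\delta$. For $\theta=1$, a block of mass $k\delta$ then splits non-trivially at rate $\binom k2\delta^2$, into $j\delta$ and $(k-j)\delta$ with $j$ uniform on $\{1,\ldots,k-1\}$. This is the evolution of cycle lengths when each transposition is applied at rate $\delta^2$. The value $\delta=0$ stands for no rounding.

\begin{Lemma}\label{Lfeller}
Let $\bx^{(n)}\to\bx$ in $\cvd$ and $\delta_n\to0$. For each $q\geq0$, the $\delta_n$-rounded process started from $\bx^{(n)}$, at time $q$, converges in law to the unrounded process started from $\bx$, at time $q$.
\end{Lemma}
{\em Proof.} Let $F\ge0$ be bounded and continuous, and let $p_k(q,\bx)$ be the expectation of $F(\bX(q))$ on the event that exactly $k$ cuts occur by time $q$. With $D_s=\exp(-\frac\theta2\int_0^s\|\bY(r)\|^2dr)$ we have $p_0(q,\bx)=\EE[D_qF(\bY(q))]$ and
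\[
p_{k+1}(q,\bx)=\frac\theta2\int_0^q \EE\Big[D_s\sum_iY_i(s)^2\int_0^1p_k\big(q-s,\bY(s)^{i,v}\big)\,dv\Big]ds,
\]
where $\by^{i,v}$ is $\by$ with its $i$th block cut at fraction $v$. The rounded analogues $p^n_k$ satisfy the same recursion with rounded cuts.

By Theorem \ref{TAld}(a) and the monotonicity of $\|\bY\|$, the law of $(D_s,\bY(s))$ is continuous in the initial state. Induction and Fatou's lemma give $\liminf_np_k^n(q,\bx^{(n)})\ge p_k(q,\bx)$, for all $q$ and all convergent sequences of initial states. Sum over $k$, and apply the result to both $F$ and $\sup F-F$. \endpf

\section{Spiked Jacobi matrices}\label{Sjac}
Fix $c>0$, and assume that either $\theta=0$ or $m=c/\theta$ is an integer. Let $J$ be the symmetric tridiagonal matrix with diagonal entries $a_k$ and off-diagonal entries $b_k>0$, all independent, where
\[
a_k\sim N(0,1),\qquad b_k^2\sim{\rm Gamma}(c-k\theta).
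\]
It is $m\times m$ if $\theta>0$. It is infinite if $\theta=0$, and then self-adjoint because $\sum1/b_k=\infty$. Its spectral measure is always taken at $e_1$. We use two known results.

\begin{itemize}
\item For $\theta>0$, the eigenvalues $\Lambda=(\Lambda_1,\ldots,\Lambda_m)$, listed in random order, have density proportional to $e^{-|\Lambda|^2/2}\prod_{j<k}|\Lambda_j-\Lambda_k|^{2\theta}$. Their weights $w$ are independent of $\Lambda$ and have the Dirichlet$(\theta,\ldots,\theta)$ law \cite{DE}. Let $\rho$ be the empirical distribution of $\Lambda$.
\item As $\theta=c/m\to0$ with $c$ fixed, $\rho$ converges weakly in probability to a deterministic measure, which we call $\rho$ in the case $\theta=0$. For $\theta=0$ the spectral measure of $J$ is the Dirichlet process with parameter $c$ and base $\rho$ \cite[Theorem 1.2]{NTT}.
\end{itemize}

Give the blocks of $\PD(m\theta)$ independent uniform colours in $\{1,\ldots,m\}$. The total masses of the colours are then Dirichlet$(\theta,\ldots,\theta)$, and they are broken in independent $\PD(\theta)$ proportions. So for every $\theta\geq0$ the spectral measure of $J$ and its mean can be written as
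\begin{equation}\label{rep}
\sum_i x_i\delta_{\lambda_i}\qquad\mbox{and}\qquad a_1=\sum_ix_i\lambda_i .
\end{equation}
Here $\bx\sim\PD(c)$ is independent of $\rho$, and given $(\bx,\rho)$ the {\em labels} $\lambda_i$ are i.i.d.\ with law $\rho$. For $\theta>0$ we have $\bx=\Frag_\theta(w)$, with proportions independent of $J$.

Call this probability measure $\PP_0$, and for $\gamma\in\R$ define
\[
d\PP_\gamma=e^{\gamma a_1-\gamma^2/2}\,d\PP_0 .
\]
The tilt can be read in two ways. It shifts $a_1$ by $\gamma$, so $J$ under $\PP_\gamma$ has the law of $J+\gamma e_1e_1^T$ under $\PP_0$, and the fragmentation is unaffected. It also factorizes over the blocks, by (\ref{rep}). Therefore
\begin{equation}\label{labels}
\begin{array}{c}
\mbox{under $\PP_\gamma$, given $(\bx,\rho)$, the labels are independent,}\\
\mbox{and $\lambda_i$ has law proportional to $e^{\gamma x_i\lambda}\rho(d\lambda)$.}
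\end{array}
\end{equation}
Let $\pi_\gamma=c\,\EE_\gamma\rho$.

\begin{Lemma}\label{Lone}
For measurable $g\ge0$,
\[
\EE_\gamma\sum_ix_i\,g(x_i,\lambda_i)=\int_0^1(1-x)^{c-1}e^{-\gamma^2x(2-x)/2}\int g(x,\lambda)\,e^{\gamma x\lambda}\,\pi_{\gamma(1-x)}(d\lambda)\,dx .
\]
\end{Lemma}
{\em Proof.} A size-biased block $x$ of $\PD(c)$ has density $c(1-x)^{c-1}$, and the other blocks, divided by $1-x$, form an independent $\PD(c)$ sequence \cite{Pit}. Under $\PP_0$ we thus have $a_1=x\lambda+(1-x)a'$, where $(\rho,a')$ is independent of $x$ and distributed as $(\rho,a_1)$, and $\lambda$ has conditional law $\rho$ given $(x,\rho,a')$. It remains to note that $c\,\EE_0[e^{\gamma(1-x)a'}\rho]=e^{\gamma^2(1-x)^2/2}\pi_{\gamma(1-x)}$. \endpf

We will use {\em spectral averaging} \cite{SW,KS,CH}. If $A$ is self-adjoint, $P$ is an orthogonal projection and $\chi=P\chi$ is a unit vector, then for Borel sets $B$
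\begin{equation}\label{SA}
\int_\R\langle\chi,1_B(A+aP)\chi\rangle\,da\le|B|,
\end{equation}
with equality when $P$ has rank one.

For $\theta=0$ the measure $\pi=\pi_\gamma$ does not depend on $\gamma$. Take $g=1_B(\lambda)$ in Lemma \ref{Lone} and integrate over $\gamma$. The left side gives $|B|$, and the integral on the right is Gaussian. Hence $\pi$ has a density, and
\begin{equation}\label{pidens}
\Big(\frac{d\pi}{d\lambda}\Big)^{-1}=\int_0^1(1-x)^{c-1}\sqrt{\frac{2\pi}{x(2-x)}}\,\exp\Big(\frac{x\lambda^2}{2(2-x)}\Big)dx .
\end{equation}

\section{Split-merge processes meet Jacobi matrices}\label{Smeet}
\begin{Proposition}\label{Pexact}
For $\theta\geq0$, the law of $\bx$ under $\PP_\gamma$ is the law at time $\gamma^2$ of the split-merge process started from $\PD(c)$.
\end{Proposition}
{\em Proof.} On configurations of total mass $1$ the jump rate is at most $(1+\theta)/2$. So the generator ${\cal A}$ of (\ref{dyn}) is a bounded operator on bounded measurable functions $F$, and the forward equation has a unique solution.

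Suppose first that $\theta>0$. Let $\bx\sim\PD(c)$ be coloured as above, and let $w_j$ be the mass of colour $j$. For $z\in\R^m$ and $0<r\leq1$, define a measure on coloured configurations of mass $r$ by
\[
M^r_z(F)=r^{c-1}\,\EE\big[e^{r\,z\cdot w}F(r\bx)\big].
\]
The size-biased deletion used in Lemma \ref{Lone} gives
\begin{equation}\label{mecke}
M^r_z\Big(\sum_{i\ {\rm of\ colour}\ j}x_i\,g(x_i,\bx\setminus x_i)\Big)=\theta\int_0^re^{vz_j}M_z^{r-v}\big(g(v,\cdot)\big)\,dv .
\end{equation}
Fix a bounded $F$ which ignores the colours, and put $\phi(z)=M_z^1(F)$,
\[
D(v)=M_z^{1-v}\big(F(\cdot\cup\{v\})\big),\qquad D(u,v)=M_z^{1-u-v}\big(F(\cdot\cup\{u,v\})\big).
\]
Then $\partial_j\phi=M_z^1(w_jF)=\theta\int_0^1e^{vz_j}D(v)\,dv$. We compute $M_z^1({\cal A}F)$ by applying (\ref{mecke}) once or twice to each term. Double integrals are over $u,v>0$, $u+v<1$.

Mergers within colour $j$ contribute
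\[
\frac{\theta^2}2\int_0^1v\,e^{vz_j}D(v)\,dv-\frac{\theta^2}2\iint e^{(u+v)z_j}D(u,v)\,du\,dv .
\]
Cuts within colour $j$ contribute the same two terms with opposite signs. So only mergers between different colours remain. For colours $j<k$ the gain term is
\[
\theta^2\iint e^{uz_j+vz_k}D(u+v)\,du\,dv=\theta^2\int_0^1\frac{e^{vz_j}-e^{vz_k}}{z_j-z_k}D(v)\,dv=\theta\,\frac{\partial_j\phi-\partial_k\phi}{z_j-z_k}.
\]
The total rate of these mergers is $\sum_{j<k}w_jw_k=\frac12-\frac12\sum_jw_j^2$, so the loss term is $\frac12\phi-\frac12\Delta\phi$. Therefore
\begin{equation}\label{inter}
M_z^1({\cal A}F)={\cal D}\phi(z)-\tfrac12\phi(z),\qquad
{\cal D}=\frac12\Delta+\theta\sum_{j<k}\frac{\partial_j-\partial_k}{z_j-z_k}.
\end{equation}
The operator ${\cal D}$ is the generator of Dyson Brownian motion with $\beta=2\theta$.

Integration by parts against the density of $\Lambda$ gives
\[
\EE_0[\Lambda_jg(\Lambda)]=\EE_0\Big[\partial_jg(\Lambda)+2\theta\sum_{k\ne j}\frac{g(\Lambda)}{\Lambda_j-\Lambda_k}\Big]
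\]
for smooth $g$ growing, with its gradient, at most exponentially. This is valid for all $\theta>0$, since $|y|^{2\theta-1}$ is locally integrable. Taking $g=(\partial_j\phi)(\sqrt q\,\cdot)$ and summing over $j$, we obtain
\[
\frac d{dq}\EE_0\,\phi(\sqrt q\Lambda)=\EE_0({\cal D}\phi)(\sqrt q\Lambda).
\]
By (\ref{rep}), $\EE_{\sqrt q}F(\bx)=e^{-q/2}\EE_0\,\phi(\sqrt q\Lambda)$, and the same formula holds with $-\sqrt q$ on the left, by symmetry. With (\ref{inter}) this gives $\frac d{dq}\EE_{\sqrt q}F(\bx)=\EE_{\sqrt q}{\cal A}F(\bx)$. This is the forward equation, with initial law $\PD(c)$.

For $\theta=0$, let $\theta=c/m\to0$ with $c$ fixed. The generators converge in operator norm. Under $\PP_0$ the pair $(\bx,\sum_ix_i\lambda_i)$ converges in law, because $\rho$ converges and $\EE_0\lambda_i^2\leq1+c$. The densities $e^{\gamma a_1-\gamma^2/2}$ are uniformly integrable, since $a_1$ is always standard normal. So the identity passes to the limit. \endpf

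\section{Scaling limits}\label{Slim}
\subsection{The masses}
Theorem \ref{TAld}(c) remains true when $\bx^{(n)}$ has infinitely many blocks. Indeed, by part (a) we can truncate each $\bx^{(n)}$ so far out that (\ref{dust}) is preserved and the law at time $q_n$ changes by $o(1)$.

\begin{Proposition}\label{Pdust}
Assume (\ref{dust}) and $\delta_n\to0$. The $\delta_n$-rounded split-merge process started from $\bx^{(n)}$, at time $q_n$, converges in law in $\cvd$. The limit $\nu^\theta_t$ depends only on $\theta$ and $t$.
\end{Proposition}
{\em Proof.} We drop $n$ from the notation. Let $\bX^T$ be built from the same Poisson processes as $\bX$, but without the cuts before time $q-T$. By Theorem \ref{TAld}(c) and Lemma \ref{Lfeller}, $\bX^T(q)$ converges in law to the process run for time $T$ from $\bX^*(t-T)$. The Prokhorov metric is complete, so it suffices to show that $\|\bX(q)-\bX^T(q)\|\to0$ in probability as $n\to\infty$ and then $T\to\infty$.

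Call a block of $\bY(q)$ {\em spoilt} if it contains an attempt made before time $q-T$. The two processes agree on the other blocks. So $\|\bX(q)-\bX^T(q)\|^2$ is at most twice the sum of the squared masses of the spoilt blocks. Since $\bY(q)$ is tight in $\cvd$, it is enough to bound, for fixed $\epsilon$ and $K$, the probability $p$ that $\|\bY(q)\|^2\le K$ and some spoilt block has mass above $\epsilon$.

Condition on $\bY(u)=\by$ and fix a block $i$. Let ${\bf Z}$ be the coalescent at time $q$ formed by the other blocks alone, so that $\|{\bf Z}\|\le\|\bY(q)\|$. Given ${\bf Z}$, the block of $\bY(q)$ containing $i$ has mean mass at most $y_i(1+(q-u)\|{\bf Z}\|^2)$. Markov's inequality and a count of attempts give
\[
p\le\frac\theta{2\epsilon}\int_0^{q-T}\big(1+K(q-u)\big)\,\EE\,\sigma_3(\bY(u))\,du .
\]

At time $u$, initial blocks $i\neq j$ are directly linked with probability at most $ux_ix_j$, independently over pairs. Three connected initial blocks are joined to some initial block by three edge-disjoint paths, possibly empty. A union bound over these paths gives, for $u\sigma_2(\bx)<1$,
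\[
\EE\,\sigma_3(\bY(u))\le\frac{\sigma_3(\bx)}{(1-u\sigma_2(\bx))^3}.
\]
By (\ref{dust}), this is at most $C(q-u)^{-3}$ for $u\le q-T$, once $T$ and $n$ are large. Hence $p\le C/T$. \endpf

From now on $h\to0$, with $c/\theta$ an integer if $\theta>0$, and
\begin{equation}\label{scal}
c=\frac1{2h^3},\quad\gamma=\sqrt c\,(1+th),\quad X_i=\frac{x_i}h,\quad E_i=\frac1{h^2}\Big(1-\frac{\lambda_i}{2\sqrt c}\Big).
\end{equation}
We call $E_i$ the {\em energy} of block $i$, and put $\mu^h_t=\sum_iX_i\delta_{E_i}$, under $\PP_\gamma$.

Dividing masses by $h$ multiplies all rates by $h^{-2}$. By Proposition \ref{Pexact}, $(X_i)$ is therefore the split-merge process started from $\PD(c)/h$, at time $\gamma^2h^2=\frac1{2h}+t+O(h)$. The sum of the $r$th powers of the jumps of a gamma process on $[0,c]$ has mean $c\,\Gamma(r)$ and variance $c\,\Gamma(2r)$. So $\PD(c)/h$ has
\[
\frac1{\sigma_2}=\frac1{2h}+O_P(h^{1/2}),\qquad\sigma_3=8h^3(1+o_P(1)),
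\]
and its largest block is $O_P(h^2\log(1/h))$. Thus (\ref{dust}) holds in probability, and
\begin{equation}\label{massconv}
(X_i)_{i\geq1}\mbox{ converges in law in $\cvd$ to }\nu_t^\theta .
\end{equation}
For $\theta=0$ the limit is the law of $\bX^*(t)$.

\subsection{The energies}
Let $\pi^h_\gamma$ be the image of $\pi_\gamma$ under $\lambda\mapsto E$. In the variables (\ref{scal}), Lemma \ref{Lone} reads
\begin{equation}\label{one}
\EE_\gamma\sum_iX_i\,g(X_i,E_i)=\int_0^{1/h}\!e^{-F_h(X,t)}\!\int g(X,E)\,e^{-(1+th)XE}\,\pi^h_{\gamma(1-hX)}(dE)\,dX .
\end{equation}
Here $-F_h=(c-1)\log(1-x)+2\sqrt c\,\gamma x-\gamma^2x(2-x)/2$ with $x=hX$. Expanding the logarithm shows that, uniformly for bounded $X$ and $t$,
\[
F_h(X,t)\to \tfrac16X^3-\tfrac12tX^2+\tfrac12t^2X .
\]
This is the cubic familiar from critical random graphs \cite{JS}.

\begin{Lemma}\label{Lenergy}
(a) For $\theta=0$, the measure $\pi^h$ has a density $\NN_h$. If $y_h\to y>0$, then $e^{-y_hE}\NN_h(E)\to e^{-yE}\NN(E)$ in $L^1(\R)$.\\
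(b) For $\theta>0$ and $\delta>0$ there is $C$ such that $\pi^h_{\gamma'}([j,j+1])\le Ce^{\delta j}$ for all small $h$, all $\gamma'\in\R$ and all $j\ge0$.
\end{Lemma}
{\em Proof.} (a) Put $x=hX$ and $Y=X/(1-x/2)\in[X,2X]$. Then (\ref{pidens}) becomes
\[
\frac1{\NN_h(E)}=\sqrt{\frac\pi2}\int_0^{1/h}\frac{e^{\Phi_h}\,dX}{\sqrt{X(1-x/2)}},
\]
where
\[
\Phi_h=(c-1)\big(\log(1-x)+hY\big)+hY-YE+\tfrac12h^2YE^2 .
\]
We have
\[
\log(1-x)+hY=-\sum_{k\ge3}\big(k^{-1}-2^{1-k}\big)x^k\le-\frac{x^3}{12}.
\]
So for fixed $E$, $\Phi_h\to-X^3/24-XE$ and $\Phi_h\le2+CX-X^3/48$. By dominated convergence $\NN_h\to\NN$ pointwise.

For any $0<a<b$, restricting the integral to $[a,b]$ gives $\NN_h(E)\le C_{a,b}\exp(\max(aE,2bE))$ for all $E$ and small $h$. Take $b<y/4$ for $E\ge0$ and $a>2y$ for $E\le0$. This provides the integrable bound needed for convergence in $L^1$.

(b) Let $I=[j,j+1]$. In the new variables, (\ref{SA}) says that $\int_\R\EE\mu_t^h(I)\,dt=2$. Now $\pi^h_{\gamma'}(I)$ is $\theta$ times a mean number of eigenvalues in $I$. By interlacing, it changes by at most $\theta$ when $\gamma'$ is changed. Use (\ref{one}), keeping only $0\le t\le1$ and $X\le\delta/2$. This gives
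\[
2\ge C^{-1}e^{-\delta(j+1)}\big(\pi^h_{\gamma'}(I)-\theta\big),
\]
as required. \endpf

\subsection{The operators}\label{Sop}
Here $\theta=0$. On sequences $(u_k)_{k\geq1}$, with the norm $\|u\|^2=h\sum_k|u_k|^2$, consider
\[
(H^hu)_k=h^{-2}\Big(u_k-\tfrac12\big(\hat b_ku_{k+1}+\hat b_{k-1}u_{k-1}+\hat a_ku_k\big)\Big),
\]
where $\hat b_0=1$ and $u_0=(1+th)u_1$. Let $\mu^h$ be its spectral measure at the first site, normalized to have total mass $1/h$. We treat two cases together.
\begin{itemize}
\item[(J)] $\hat a_k=a_k/\sqrt c$ and $\hat b_k=b_k/\sqrt c$, under $\PP_0$. Then $\mu^h$ has the law of $\mu^h_t$.
\item[(A)] $\hat a_k=-2h^{3/2}V_k$ and $\hat b_k=1$. Then $h^2H^h$ is the operator of Theorem \ref{Tand}, and the atoms of $\mu^h$ have the masses ranked there.
\end{itemize}

Put $d_k=(u_k-\hat b_{k-1}u_{k-1})/h$, $\Psi_k=(u_k,d_k)^T$ and $\eta_k=(1-\hat b_k^2-\hat a_k)/h$. The boundary condition is $d_1=-tu_1$. The recursion $H^hu=zu$ is
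\begin{equation}\label{transfer}
\Psi_{k+1}=\frac1{\hat b_k}\begin{pmatrix}1-\hat a_k-2h^2z&h\\ \eta_k-2hz&1\end{pmatrix}\Psi_k=(I+\eta_kU+hB_z+R_k)\Psi_k,
\end{equation}
where $U=\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$ and $B_z=\left(\begin{smallmatrix}0&1\\-2z&0\end{smallmatrix}\right)$, and the second equality defines $R_k$. These transfer matrices have determinant $1$.

In both cases the $\eta_k$ are i.i.d.\ with mean $0$ and variance $4h$, and satisfy Lindeberg's condition. Also $\EE\sup_{|z|\le K}\|R_k\|=O(h^{3/2})$. Let $S_k=\sum_{j<k}\eta_j$. By the theorems of Donsker and Skorokhod we may assume, along any given sequence $h\to0$, that almost surely
\begin{equation}\label{coupling}
S_{\lceil s/h\rceil}\to2W(s)\mbox{ locally uniformly},\qquad \sum_{k\le K/h}\ \sup_{|z|\le K}\|R_k\|\to0\ \mbox{ for all }K .
\end{equation}

\begin{Lemma}\label{Lop}
Almost surely under (\ref{coupling}), if $\Psi_1$ converges, then $\Psi_{\lceil s/h\rceil}$ converges to the corresponding solution $(f(s),f'(s))$ of (\ref{ode}), locally uniformly in $(s,z)$. Moreover $\mu^h\to\mu_{0,t}$ vaguely.
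\end{Lemma}
{\em Proof.} Since $U^2=0$, the vectors $(I-S_kU)\Psi_k$ evolve by the matrices
\[
I+(I-S_{k+1}U)(hB_z+R_k)(I+S_kU).
\]
Up to errors whose sum tends to $0$, this is the Euler scheme for the linear system with continuous coefficient $(I-2WU)B_z(I+2WU)$. That system is (\ref{ode}), and the first claim follows from Gronwall's inequality.

For ${\rm Im}\,z>0$, let $u$ be the square summable solution of (\ref{transfer}) with $|\Psi_1|=1$. It is a multiple of $(H^h-z)^{-1}e_1$. The equation at the first site and the resolvent identity give
\[
\int\frac{\mu^h(dE)}{E-z}=\frac{-2u_1}{d_1+tu_1},\qquad 2\,{\rm Im}\,z\,\|u\|^2={\rm Im}(d_1\bar u_1)\le1 .
\]
By Fatou's lemma, every limit point of $\Psi_1$ is the initial value of a square integrable solution, hence of a multiple of $\psi_z$. So the Stieltjes transforms converge to (\ref{weyl}). Pointwise convergence of Herglotz functions implies vague convergence of their measures. \endpf

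\section{Conclusions}\label{Sconc}
\subsection{Proof of Theorem \ref{Tmain}}
Let $\theta=0$. All coordinates of $\bX^*(t)$ are positive. By (\ref{massconv}), (\ref{labels}) and Lemma \ref{Lenergy}(a), the masses and energies converge jointly in law, in $\cvd\times\R^{\mathbb N}$, to those described in the theorem.

Let $\chi_\epsilon$ be a continuous cutoff, equal to $0$ on $[0,\epsilon/2]$ and to $1$ on $[\epsilon,\infty)$. Then the measures $\sum_iX_i\chi_\epsilon(X_i)\delta_{E_i}$ converge in law to their limiting counterpart. For a bounded open interval $I$, (\ref{one}) and Lemma \ref{Lenergy}(a) give
\[
\EE_\gamma\sum_iX_i\,1_{(X_i<\epsilon,\ E_i\in I)}\le C_I\,\epsilon
\]
uniformly in small $h$. By Fatou's lemma the same bound holds in the limit. Hence $\mu^h_t$ converges in law, for the vague topology, to $\sum_iX_i^*(t)\delta_{E_i}$.

By Lemma \ref{Lop}, $\mu^h_t$ also converges in law to $\mu_{0,t}$. So the two limits have the same law. The $E_i$ are almost surely distinct, so the atoms have masses exactly $X_i^*(t)$. \endpf

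\subsection{Proof of Theorem \ref{Tsm}}
By Proposition \ref{Pdust} and Lemma \ref{Lfeller}, the process run for time $s$ from $\nu_t^\theta$ has law $\nu_{t+s}^\theta$. So there is an eternal process $\bX^\theta$ with these marginals. The same two results and the Markov property give (a).

For (b), let ${\cal E}^h_1(t)<{\cal E}^h_2(t)<\cdots$ be the eigenvalues of $J+\gamma e_1e_1^T$ under $\PP_0$, on the energy scale (\ref{scal}). Let $w_k^h(t)$ be their weights divided by $h$. Let ${\cal E}_k(t)$ and $w_k(t)$ be the eigenvalues and weights of $H_{\theta,t}$. In our normalization, \cite[Theorem 1.5]{BV} states that ${\cal E}^h_k(t)\to{\cal E}_k(t)$ in law, jointly over any finite set of pairs $(k,t)$.

The parameter $t$ enters the quadratic form of $H_{\theta,t}$ through the term $-\frac t2f(0)^2$, and likewise for the matrix. The eigenvalues are simple, so first order perturbation theory gives
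\[
\frac{d}{dt}{\cal E}_k(t)=-\frac12w_k(t),\qquad \frac{d}{dt}{\cal E}^h_k(t)=-\frac12w^h_k(t).
\]
The sum of the $k$ lowest eigenvalues is concave in $t$, being an infimum of affine functions. When concave functions converge on a dense set, their derivatives converge wherever the limit is differentiable. With Skorokhod's representation, this shows that $({\cal E}^h_j(t),w^h_j(t))_{j\le k}$ converges in law to $({\cal E}_j(t),w_j(t))_{j\le k}$. So $\Frag_\theta$ of the first $k$ weights converges in law.

It remains to rule out large blocks coming from later eigenvalues. Apply (\ref{one}) and Lemma \ref{Lenergy}(b) with $\delta=\epsilon/4$. For any $M$ and any integer $K\geq0$, the probability that a block of mass above $\epsilon$ comes from an eigenvalue of index above $k$ is at most
\[
\PP(X_1>M)+\PP\big({\cal E}^h_k(t)\le K\big)+C_{\epsilon,M}\sum_{j\ge K}e^{-\epsilon j/4}.
\]
Let $h\to0$, then $k\to\infty$, then $K\to\infty$, then $M\to\infty$. The bound tends to $0$. In view of (\ref{massconv}), $\Frag_\theta(w_1(t),\ldots,w_k(t))$ converges in law to $\nu_t^\theta$ in the product topology as $k\to\infty$. These ranked sequences increase coordinatewise to $\Frag_\theta$ of all the weights, which proves (b). \endpf

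\subsection{Proof of Theorem \ref{Tand}}
We work in case (A) of Section \ref{Sop}, under (\ref{coupling}). Vague convergence does not control individual atoms, which might escape to infinity or break up. Step 1 excludes the first possibility, and Steps 2 and 3 the second.

\smallskip\noindent
{\em Step 1. Almost surely, $\mu^h(\{E^h\})\to0$ whenever $|E^h|\to\infty$.}

Let $u$ be an eigenvector for $E=E^h$ with $\|u\|=1$, so that the atom has mass $u_1^2$. Passing to subsequences, there are three cases:
\begin{itemize}
\item[(i)] $E\to-\infty$;
\item[(ii)] $2h^{-2}-E$ is bounded above;
\item[(iii)] both $E$ and $2h^{-2}-E$ tend to $+\infty$.
\end{itemize}

For (i) and (ii) put $v_k=\zeta(kh)u_k$, where $\zeta$ is smooth, equals $1$ near $0$ and vanishes on $[1,\infty)$. Write $\nabla v_k=(v_{k+1}-v_k)/h$. The eigenvalue equation gives
\[
\langle v,(H^h-E)v\rangle=\frac1{2h}\sum_k\big(\zeta(kh+h)-\zeta(kh)\big)^2u_ku_{k+1}=O(1),
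\]
while
\[
\langle v,H^hv\rangle=\frac12\|\nabla v\|^2-\frac t2v_1^2+\frac12\sum_k\eta_kv_k^2 .
\]
By summation by parts and (\ref{coupling}), both $v_1^2$ and $|\sum_k\eta_kv_k^2|$ are at most $C\|v\|\,\|\nabla v\|$. In case (i) it follows that $\|\nabla v\|$ is bounded and $\|v\|\to0$, so $v_1\to0$.

In case (ii) put $\tilde v_k=(-1)^kv_k$. The last bounds also hold with $\nabla\tilde v$ in place of $\nabla v$, so
\[
\tfrac12\|\nabla\tilde v\|^2+v_1^2/h=2h^{-2}\|v\|^2-\tfrac12\|\nabla v\|^2\le C+C\|\nabla\tilde v\| .
\]
Hence $v_1^2=O(h)$.

In case (iii) write $1-h^2E=\cos\kappa$ with $\kappa\in(0,\pi)$. Then $g:=h/\sin\kappa\to0$. The vectors $Z_k=(u_k,(u_k\cos\kappa-u_{k-1})/\sin\kappa)^T$ satisfy $Z_{k+1}=O_\kappa(I+g\eta_kU)Z_k$, where $O_\kappa$ is the clockwise rotation by $\kappa$. Fix $L$ and a small $\delta$. By (\ref{coupling}), the sites $k\le L/h$ can be divided into a bounded number of stretches on each of which $S_k$ varies by at most $\delta$. On a stretch starting at $j$, put $s_k=S_k-S_j$. The vectors $(I-gs_kU)Z_k$ evolve by
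\[
(I-gs_{k+1}U)\,O_\kappa\,(I+gs_{k+1}U)=O_\kappa+O(h\delta),
\]
because conjugation leaves the part $\cos\kappa\cdot I$ of $O_\kappa$ unchanged. The changes of variable at the ends of the stretches are $I+o(1)$. Since $\delta$ is arbitrary, $Z_k=O_\kappa^{k-1}Z_1+o(|Z_1|)$ uniformly in $k\le L/h$. For any phase $\vartheta$ we have $h\sum_{k\le L/h}\cos^2(k\kappa+\vartheta)=L/2+O(g)$. So $1\ge(L/2+o(1))\,u_1^2$, and $L$ is arbitrary.

\smallskip\noindent
{\em Step 2. Decay at a fixed energy.}

Fix $r\in(0,1]$ and let $k_0=\lfloor r/h\rfloor+1$. For $L\geq2$, call $E\in\R$ {\em $L$-good} if (\ref{transfer}) with $z=E$ has a non-zero solution such that $|\Psi_k|\le e^{-\sqrt{kh}}|\Psi_{k_0}|$ for all $k\ge L/h$. This depends only on $(V_k)_{k\ge k_0}$. We show that for each $E$,
\begin{equation}\label{good}
\lim_{L\to\infty}\limsup_{h\to0}\PP(E\mbox{ is not $L$-good})=0 .
\end{equation}

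Let $T(\ell)$ be the transfer matrix of $(f,f')$ over $[0,\ell]$ for the white noise operator. The matrices $U$ and $B_E$ generate the Lie algebra of $SL_2(\R)$, so the support of $T(1)$ generates this group. Furstenberg's theorem \cite[Chapters II--III]{BL} then gives that $\ell^{-1}\EE\log|T(\ell)^{-1}v|$ has a positive limit, uniformly over unit vectors $v$. Fix an integer $\ell$ with $\inf_v\EE\log|T(\ell)^{-1}v|\ge2$.

Let $A_1,A_2,\ldots$ be the transfer matrices over consecutive stretches of $\lfloor\ell/h\rfloor$ sites, starting at $k_0$. Let $A_j^*$ be the largest norm of a partial product from the start of stretch $j$. The inequalities of Doob and Gronwall give $\EE(A^*_j)^2\le C$ uniformly in $h$. Also $\|A_j^{-1}\|=\|A_j\|$, and $A_j$ converges in law to $T(\ell)$ by Lemma \ref{Lop}. So for small $h$ and every unit $v$, the variable $\log|A_j^{-1}v|$ has mean at least $1$ and variance at most $C$.

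Prescribe a deterministic non-zero value of $\Psi$ at the end of stretch $n$, and solve backwards. Let $v_j$ be the direction of $\Psi$ at the end of stretch $j$, and $\xi_j=\log|A_j^{-1}v_j|$. Since $v_j$ depends only on $A_{j+1},\ldots,A_n$, the $\xi_j$ minus their conditional means are martingale differences in decreasing $j$. Apply Kolmogorov's inequality on the index ranges $[1,2^i\wedge n]$ with $2^i\geq K$, and Markov's inequality to the $A_j^*$. With probability at least $1-C/K$,
\[
\xi_1+\cdots+\xi_j\ge j/2\quad\mbox{and}\quad A^*_{j+1}\le e^{j/4}\qquad\mbox{for all }K\le j<n .
\]
Then $|\Psi_k|\le e^{-j/4}|\Psi_{k_0}|$ on stretch $j+1$, for these $j$. The events that some solution with $|\Psi_{k_0}|=1$ obeys these bounds decrease in $n$. By compactness, on their intersection a single solution obeys them for all $j\geq K$. This proves (\ref{good}).

\smallskip\noindent
{\em Step 3. The other energies carry little spectral mass.}

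Fix a compact interval $I$ and $\epsilon>0$. Let $\varphi^h_E$ be the solution with $\Psi_1=(1,-t)^T$. By Lemma \ref{Lop}, we can choose $r$ so that for small $h$ the event
\[
\Omega=\{\varphi^h_E(k)\ge1/2\mbox{ for all }k<k_0\mbox{ and all $E$ within distance $1$ of }I\}
\]
has probability at least $1-\epsilon$. Let ${\cal B}_L$ be the set of $E\in I$ that are not $L$-good. By (\ref{good}) and Fubini's theorem, $\lim_L\limsup_h\EE|{\cal B}_L|=0$.

Let $P$ be the projection on the sites $k<k_0$, and $\chi$ their normalized indicator. Let $\mu^{h,a}$ be the analogue of $\mu^h$ for $H^h+aP$. The set ${\cal B}_L$ does not depend on $a$. On $\Omega$, for $0\le a\le1$,
\[
\langle\chi,1_{{\cal B}_L}(H^h+aP)\chi\rangle=\int_{{\cal B}_L}\langle\chi,\varphi^h_{E-a}\rangle^2\,\mu^{h,a}(dE)\ge\frac r8\,\mu^{h,a}({\cal B}_L).
\]
By (\ref{SA}), $\int_0^1\mu^{h,a}({\cal B}_L)\,da\le8|{\cal B}_L|/r$ on $\Omega$.

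Adding $aP$ shifts at most $1/h$ of the $V_k$ by $a\sqrt h$ each. If ${\cal I}$ is the Fisher information, each shift costs at most ${\cal I}a^2h/4$ in squared Hellinger distance. So the law of the potential changes by at most $a\sqrt{\cal I}/2$ in total variation. Average over $a\in[0,a_0]$, where $a_0\leq1$ and $a_0\sqrt{\cal I}\le2\epsilon$. We get
\begin{equation}\label{badmass}
\limsup_{L\to\infty}\ \limsup_{h\to0}\ \PP\big(\mu^h({\cal B}_L)>\epsilon\big)\le2\epsilon .
\end{equation}

\smallskip\noindent
{\em Step 4. Matching the atoms.}

Since $\int\varphi^h_E(k)^2\mu^h(dE)=1/h$ for all $k$, the solution $\varphi^h_E$ grows at most polynomially for $\mu^h$-almost every $E$. If such an $E$ is $L$-good, the constant Wronskian of $\varphi_E^h$ with the decaying solution vanishes, so $\varphi^h_E$ is a multiple of that solution. Then $E$ is an eigenvalue, with mass $\|\varphi_E^h\|^{-2}$. By Lemma \ref{Lop}, $|\Psi_{k_0}|$ is bounded for $E\in I$ and small $h$. So the sites $k\geq L/h$ contribute to $\|\varphi_E^h\|^2$ an amount that tends to $0$ as $L\to\infty$, uniformly over these $E$ and $h$.

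Let $E_0$, in the interior of $I$, be an atom of $\mu_{0,t}$ of mass $w>\epsilon$. The continuous solution at $E_0$ with initial value $(1,-t)$ has squared norm $1/w$. For small $h$, a given neighbourhood of $E_0$ has $\mu^h$-mass above $\epsilon$. Outside the event in (\ref{badmass}), it therefore contains an $L$-good eigenvalue $E$. Take $L$ large and then the neighbourhood small. By Lemma \ref{Lop}, $\|\varphi^h_E\|^2\le1/w+\epsilon$ for small $h$. Vague convergence gives the matching upper bound on the mass.

As $I$ and $\epsilon$ are arbitrary, each atom of $\mu_{0,t}$ is the limit in probability, in position and mass, of a single atom of $\mu^h$. Pass to a subsequence along which this holds almost surely for all atoms. Remove from $\mu^h$ the atoms matched with the $k$ largest atoms of $\mu_{0,t}$. By vague convergence and Step 1, the largest remaining mass is asymptotically at most the $(k+1)$st mass of $\mu_{0,t}$. So the ranked masses converge, and Theorem \ref{Tmain} identifies the limit. \endpf

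\section{Some questions and remarks}\label{Sq}
{\bf 1.} By Theorem \ref{Tmain}, for $s<t$ the weights of $H_{0,t}$ can be obtained, in law, by grouping the weights of $H_{0,s}$. In particular $\sum_f f(0)^4$ is stochastically increasing in $t$. Is there a natural stationary evolution of the white noise under which the weights follow the coalescent as a process? This would be the spectral counterpart of \cite{Lim}.

\smallskip\noindent
{\bf 2.} Theorems \ref{TAld}(b) and \ref{Tmain} give two functionals of Brownian motion with the same law. Is there a path transformation that maps one to the other?

\smallskip\noindent
{\bf 3.} Do the non-standard eternal coalescents of \cite{AL}, or suitable mixtures of them, have spectral representations? What are all the eternal split-merge processes when $\theta>0$?

\smallskip\noindent
{\bf 4.} The density assumption in Theorem \ref{Tand} is used only in Step 3. Does the theorem hold for Bernoulli potentials? Does the convergence hold in $\cvd$?

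\end{document}
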